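\documentclass[10pt]{article}
\usepackage[english]{babel}
\usepackage{latexsym,amsfonts,amsmath,enumerate,amsthm,amssymb}
\title{\sc {\huge Isometries of the length spectrum metric on Teichm\"uller spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\let\epsilon=\varepsilon
\let\phi=\varphi
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Tqc}{\mathcal{T}_{\mathrm{qc}}}
\newcommand{\Tls}{\mathcal{T}_{\mathrm{ls}}}

\begin{document}
\maketitle

{\sc Abstract.-} We prove that a surjective isometry between two Teichm\"uller spaces with the length spectrum metric is induced by a homeomorphism of the underlying surfaces. The only exception is the classical identification of the spaces of the once-punctured torus and the four-punctured sphere. The surfaces may be of finite or infinite type, and no bound on their geometry is assumed. In infinite type the result covers both the quasiconformal and the length spectrum Teichm\"uller spaces. As a consequence, we obtain the isometry group of Thurston's asymmetric metric for all these surfaces. \\
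\mbox{}

{\sc AMS Classification (2020):} 30F60, 32G15, 53C23, 57K20 \\
\mbox{}

\section{Introduction}\label{sec:1}

In 1972, Sorvali \cite{Sor} proposed to measure the distance between two hyperbolic structures on a surface by comparing the lengths of their closed geodesics. Let $S$ be a connected orientable surface without boundary, of finite or infinite topological type. Let $\cS$ be the set of \emph{curves} on $S$, by which we mean homotopy classes of simple closed curves that bound neither a disc nor a once-punctured disc. We exclude the closed torus and the spheres with at most three punctures. A \emph{hyperbolic structure} on $S$ is a homeomorphism from $S$ onto a complete hyperbolic surface in which every puncture (isolated planar end) is a cusp. Two structures are identified if the change of marking is homotopic to an isometry. Writing $\ell_x(\gamma)$ for the length of the geodesic representative of $\gamma\in\cS$ in the structure $x$, put
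\begin{equation}\label{eq:def}
L(x,y)=\log\sup_{\gamma\in\cS}\frac{\ell_y(\gamma)}{\ell_x(\gamma)}
\mbox{\quad and\quad}
d(x,y)=\max\{L(x,y),L(y,x)\}.
\end{equation}
The function $L$ is \emph{Thurston's asymmetric metric} \cite{Thu}, and $d$ is the \emph{length spectrum metric}.

A hyperbolic structure $b$ determines two spaces. The \emph{quasiconformal Teichm\"uller space} $\Tqc(b)$ consists of the quasiconformal deformations of $b$. It is contained in the \emph{length spectrum Teichm\"uller space} $\Tls(b)=\{x\colon d(b,x)<\infty\}$. If $S$ has finite type, both are the usual Teichm\"uller space $\mathcal{T}(S)$. In infinite type they depend on $b$ and may differ \cite{ALPS,LP}. To treat them together, we call a non-empty set $M$ of hyperbolic structures on $S$ a \emph{Teichm\"uller space of $S$} if
\[
\Tqc(b)\subseteq M\subseteq\Tls(b)\mbox{\quad for all }b\in M.
\]

The length spectrum metric has mostly been studied by comparing it with the Teichm\"uller metric. The two give the same topology in finite type \cite{Li,Liu}, but not always in infinite type \cite{Shi}. For further results see \cite{ALPS,CR,LP,Sar}, and for surveys and problems on $L$ and its symmetrisations see \cite{PT,Su}.

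We are concerned with the isometries of $(M,d)$. A homeomorphism $h\colon S\to S'$ carries hyperbolic structures on $S$ to hyperbolic structures on $S'$, and the resulting map $h_*$ preserves $L$ and $d$. There is one other well-known example. The once-punctured torus $S_{1,1}$ and the four-punctured sphere $S_{0,4}$ both cover the sphere with one cusp and three cone points of order two. This yields a bijection $\iota\colon\mathcal{T}(S_{1,1})\to\mathcal{T}(S_{0,4})$ that doubles the length of the curve of each slope, and so preserves $L$ and $d$.

The question is whether there are any others. For the Teichm\"uller metric it was answered by Royden \cite{Roy} and by Earle and Kra \cite{EK}, and Markovic \cite{Mar} classified the biholomorphic maps in infinite type. For Thurston's metric, Walsh \cite{Wa1} proved that every isometry of $\mathcal{T}(S)$ is a mapping class when $S$ has finite type and is not $S_{0,4}$, $S_{1,1}$ or $S_{1,2}$. The punctured torus was treated in \cite{DLRT}, and infinitesimal versions were obtained in \cite{HOP,Pan}. These theorems do not apply to $d$, since an isometry of $d$ need not a priori respect which of the two terms in (\ref{eq:def}) is the larger. For Thompson's metric on a cone, which is given by the same kind of formula, there are in fact isometries that exchange the two terms \cite{Wa2}. Francaviglia and Martino \cite{FrM} solved the analogous problem for Outer space. As far as we know, the isometries of $d$ have not been determined even in finite type, nor those of $L$ in infinite type.

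The following two theorems settle these problems.

\begin{theorem}\label{thm:1.1}
Let $M$ and $M'$ be Teichm\"uller spaces of surfaces $S$ and $S'$, and let $f\colon (M,d)\to(M',d)$ be a surjective isometry. Unless $S$ and $S'$ are $S_{1,1}$ and $S_{0,4}$ in some order, there is a homeomorphism $h\colon S\to S'$ such that
\[
f=h_*.
\]
If $S=S_{1,1}$ and $S'=S_{0,4}$, then $f=\iota\circ h_*$ for some homeomorphism $h$ of $S$.
\end{theorem}

Let $\mathrm{Mod}^\pm(M)$ be the group of homotopy classes of homeomorphisms $h$ of $S$ with $h_*M=M$. In finite type this is the extended mapping class group. For $M=\Tqc(b)$ it consists of the classes that contain a quasiconformal or anti-quasiconformal self-map of $b$, and for $M=\Tls(b)$ of those with $d(b,h_*b)<\infty$.

\begin{theorem}\label{thm:1.2}
For every Teichm\"uller space $M$,
\[
\mathrm{Isom}(M,d)=\mathrm{Isom}(M,L)=\{h_*\colon h\in\mathrm{Mod}^\pm(M)\}.
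\]
\end{theorem}

Our approach comes from the work of Lemmens and Walsh \cite{LW} on polyhedral Hilbert geometries, which also underlies \cite{Wa1,Wa2}. They let an isometry act on the Busemann points of the horoboundary, single out special Busemann points in purely metric terms, and then decide whether the Funk and reverse-Funk halves of the metric can be exchanged. Here the halves are $L$ and its reverse, and the special points are the functions $\log\ell_\cdot(\gamma)$. Since $M$ need not be locally compact, and we have no description of its horoboundary, we recognise these functions by a different property, which we call stability.

\section{Length functions}\label{sec:2}

We write $i(\cdot,\cdot)$ for the geometric intersection number, and say that $\eta$ \emph{crosses} $\gamma$ if $i(\eta,\gamma)>0$. Any two curves are crossed by a common third curve. The following standard facts hold for every hyperbolic structure $x$; see \cite{Bus,FaM}.

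\begin{enumerate}[(F1)]
\item Let $w(\ell)=\operatorname{arcsinh}(1/\sinh(\ell/2))$, so that $w(\ell)\geq\log(1/\ell)$ for $\ell\leq 1$. The \emph{collar} of $\gamma\in\cS$, that is, its neighbourhood of radius $w(\ell_x(\gamma))$, is an embedded annulus. A simple closed geodesic $\eta\neq\gamma$ meets it in exactly $i(\eta,\gamma)$ arcs, each joining the two boundary circles. In particular,
\begin{equation}\label{eq:collar}
\ell_x(\eta)\geq 2\,w(\ell_x(\gamma))\,i(\eta,\gamma).
\end{equation}
\item If a point lies on a non-contractible loop whose length $\rho$ is below a universal constant, then it lies either in the collar of a simple closed geodesic of length at most $\rho$, or in a cusp region that no simple closed geodesic enters.
\item The lengths $\ell_x(\gamma)$, $\gamma\in\cS$, determine $x$.
\end{enumerate}
In infinite type, (F3) follows from the finite type case. Indeed, two structures with the same lengths have conjugate holonomies on each subsurface of an exhaustion, and the conjugating isometry is unique, hence the same for all of them.

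Given $\gamma\in\cS$, let $x^s\in\Tqc(x)$ be obtained from $x$ by a Fenchel--Nielsen twist along $\gamma$ through the signed distance $s$. We call $s\mapsto x^s$ the \emph{twist line} of $\gamma$ through $x$. We choose signs so that the Dehn twist $T_\gamma$ satisfies
\[
\ell_x(T_\gamma^n\eta)=\ell_{x^{n\lambda}}(\eta),\mbox{\quad where }\lambda=\ell_x(\gamma).
\]
The next lemma is a version of the twisting estimates of Minsky \cite{Min}. We prove it because we need constants that are independent of the surface.

\begin{lemma}\label{lem:twist}
Let $\gamma,\eta\in\cS$, and put $\lambda=\ell_x(\gamma)$ and $i=i(\eta,\gamma)$. There exist $m>0$ and $s_0\in\mathbb{R}$ such that
\begin{equation}\label{eq:V}
\big|\ell_{x^s}(\eta)-m-i|s-s_0|\big|\leq(6\lambda+2)\,i\mbox{\quad for all }s\in\mathbb{R}.
\end{equation}
Moreover, there is a constant $C$, depending only on $x$ and $\gamma$, such that
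\begin{equation}\label{eq:twist}
|\ell_{x^s}(\eta)-\ell_x(\eta)|\leq i|s|
\mbox{\quad and\quad}
\big|\ell_{x^s}(\eta)-i|s|\big|\leq C\ell_x(\eta).
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $i>0$. In the universal cover of $x^s$, fix a lift $\tilde\gamma$ of $\gamma$, and let $g$ be the deck transformation that translates it by $\lambda$. The lifts of $\eta$ that cross $\tilde\gamma$ fall into $i$ orbits under $g$, with representatives $\tilde\eta_1,\dots,\tilde\eta_i$. Let $\tau_j(s)$ be the signed distance between the orthogonal projections to $\tilde\gamma$ of the two endpoints of $\tilde\eta_j$. The angle between $\tilde\eta_j$ and $\tilde\gamma$ has cosine $\tanh(\tau_j(s)/2)$. So, the cosine formula of Wolpert \cite{Wol} and Kerckhoff \cite{Ke1} reads
\begin{equation}\label{eq:cos}
\frac{d}{ds}\ell_{x^s}(\eta)=\sum_{j=1}^i\tanh(\tau_j(s)/2).
\end{equation}
As $\eta$ is simple, we may take each $\tilde\eta_j$ to lie between $\tilde\eta_1$ and $g\tilde\eta_1$. Hence $|\tau_j(s)-\tau_1(s)|\leq\lambda$.

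On each side of $\tilde\gamma$, the geodesic $\tilde\eta_1$ next crosses another lift of $\gamma$, and which lift it crosses does not depend on $s$. That lift is disjoint from its translate by $g$, so its projection to $\tilde\gamma$ is an interval of length at most $\lambda$. This interval contains the projection of the corresponding endpoint of $\tilde\eta_1$. The twist moves the two intervals rigidly, by $s$ relative to each other. Therefore $|\tau_1(s)-\tau_1(0)-s|\leq2\lambda$, and with $s_0=-\tau_1(0)$ we get
\[
|\tau_j(s)-(s-s_0)|\leq3\lambda\mbox{\quad for all $j$ and $s$}.
\]
Thus each summand in (\ref{eq:cos}) differs from the sign of $s-s_0$ by at most $2\min\{1,e^{3\lambda-|s-s_0|}\}$. Integrating from $s_0$ gives (\ref{eq:V}) with $m=\ell_{x^{s_0}}(\eta)$.

The first inequality in (\ref{eq:twist}) is immediate from (\ref{eq:cos}). Put $E=(6\lambda+2)i$. Taking $s=0$ in (\ref{eq:V}) gives $i|s_0|\leq\ell_x(\eta)+E$, so that
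\[
i|s|-\ell_x(\eta)-2E\leq\ell_{x^s}(\eta)\leq i|s|+\ell_x(\eta).
\]
By (\ref{eq:collar}), $E$ is at most a constant times $\ell_x(\eta)$.
\end{proof}

From now on $M$ is a Teichm\"uller space of $S$ with a base-point $b$. Spaces of functions on $M$ carry the topology of pointwise convergence. For $\eta\in\cS$, define
\[
p_\eta(x)=\ell_x(\eta)/\ell_b(\eta).
\]
Let $P$ be the closure of $\{p_\eta\colon\eta\in\cS\}$. Since $|\log p_\eta(x)|\leq d(b,x)$, the set $P$ is compact and consists of positive functions. Put
\[
\cP=\{cp\colon c>0,\ p\in P\}\mbox{\quad and\quad}\cQ=\cP\cup\{1/p\colon p\in\cP\}.
\]
By compactness,
\begin{equation}\label{eq:max}
d(x,y)=\max_{G\in\cQ}\log\frac{G(x)}{G(y)}\mbox{\quad for all }x,y\in M.
\end{equation}

\begin{lemma}\label{lem:int}
For each $\delta\in\cS$ there is a continuous positively homogeneous function $i(\cdot,\delta)\colon\cP\to[0,\infty)$ with $i(p_\eta,\delta)=i(\eta,\delta)/\ell_b(\eta)$ for all $\eta\in\cS$. For $p\in\cP$ the following hold.
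\begin{enumerate}[(i)]
\item Along every twist line of $\delta$ we have $p(x^s)/|s|\to i(p,\delta)$ as $|s|\to\infty$. If $i(p,\delta)=0$, then $p$ is constant on the line.
\item If $b_n=b^{n\ell_b(\delta)}$ on the twist line of $\delta$ through $b$, and $\delta'$ crosses $\delta$, then
\[
p(b_n)\geq2\,w(\ell_b(\delta'))\big(n\,i(p,\delta)-i(p,\delta')\big)\mbox{\quad for all }n\geq0.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By (\ref{eq:twist}), $p_\eta(b^s)/s$ converges to $i(\eta,\delta)/\ell_b(\eta)$ as $s\to\infty$, uniformly in $\eta$. So, $p(b^s)/s$ converges uniformly on $P$ to a continuous function, which we extend to $\cP$ by homogeneity. It follows that any homogeneous non-strict inequality between finitely many lengths and intersection numbers that holds for all curves $\eta$ passes to $\cP$. Applied to (\ref{eq:twist}), this gives (i).

For (ii), note that $T_\delta^{-n}\delta'$ has length $\ell_b(\delta')$ in $b_n$. Now combine (\ref{eq:collar}) with the inequality
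\[
i(\eta,T_\delta^{-n}\delta')\geq n\,i(\delta,\delta')\,i(\eta,\delta)-i(\eta,\delta');
\]
see \cite[Proposition 3.4]{FaM}.
\end{proof}

The next proof adapts the normal families argument used by Kerckhoff \cite{Ke2}.

\begin{lemma}\label{lem:analytic}
If $G,G'\in\cQ$ agree on a neighbourhood of $y$ in $(M,d)$, then they agree on $\Tqc(y)$.
\end{lemma}
\begin{proof}
Write the surface $y$ as $\mathbb{H}^2/\Gamma$, and let $x\in\Tqc(y)$ be given by a $\Gamma$-invariant Beltrami coefficient $\mu$ of norm $k\in(0,1)$. Extend $\mu$ to the lower half-plane by reflection. For complex $s$ with $|s|<1/k$, the normalised quasiconformal map with coefficient $s\mu$ depends holomorphically on $s$ \cite{AB}. It conjugates each hyperbolic element of $\Gamma$ to a loxodromic M\"obius transformation. For real $s$ it defines a point $y_s\in\Tqc(y)$, with $y_0=y$ and $y_1=x$.

Taking the logarithm of the multiplier, we see that $s\mapsto\ell_{y_s}(\eta)/\ell_y(\eta)$ extends to a holomorphic function on the disc $|s|<1/k$ with positive real part and value $1$ at $0$. The family of all such functions is compact. Hence $p(y_s)$ is real-analytic on $(-1/k,1/k)$ for each $p\in\cP$. Moreover, Harnack's inequality gives $d(y,y_s)\to0$ as $s\to0$. So, the real-analytic functions $G(y_s)$ and $G'(y_s)$ agree near $s=0$, and therefore at $s=1$.
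\end{proof}

We shall also need a way of finding short curves.

\begin{lemma}\label{lem:short}
There is a universal constant $\epsilon_0>0$ with the following property. Suppose that $\eta,\delta\in\cS$ satisfy $\ell_x(\eta)\leq\epsilon\,i(\eta,\delta)$ and $\ell_x(\delta)\leq\Lambda$, where $0<\epsilon\leq\Lambda$ and $\epsilon\Lambda\leq\epsilon_0$. Then some $\alpha\in\cS$ crosses $\delta$ and has $\ell_x(\alpha)\leq3\sqrt{\epsilon\Lambda}$.
\end{lemma}
\begin{proof}
Let $N=\lceil\sqrt{\Lambda/\epsilon}\,\rceil$, so that $N\epsilon\leq2\sqrt{\epsilon\Lambda}$ and $\Lambda/N\leq\sqrt{\epsilon\Lambda}$. If $i(\eta,\delta)\leq N$, take $\alpha=\eta$. Otherwise, by averaging, some arc of $\eta$ of length at most $N\epsilon$ contains $N+1$ points of $\eta\cap\delta$. Two of them are joined by an arc of $\delta$ of length at most $\Lambda/N$. Together with the arc of $\eta$ between them, this gives a loop of length at most $3\sqrt{\epsilon\Lambda}$. The loop is not contractible, because distinct geodesics in $\mathbb{H}^2$ meet at most once.

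By (F2), $\delta$ meets the collar of a curve $\alpha$ of length at most $3\sqrt{\epsilon\Lambda}$. By (F1), either $\alpha$ crosses $\delta$ or $\alpha=\delta$. In the second case (\ref{eq:collar}) would give $\sqrt{\epsilon\Lambda}\geq\epsilon\geq2w(3\sqrt{\epsilon\Lambda})$, which is false if $\epsilon_0$ is small.
\end{proof}

\section{The horoboundary and stable Busemann points}\label{sec:3}

A \emph{horofunction} of a metric space $(M,d)$ with base-point $b$ is a pointwise limit of functions $d(\cdot,y)-d(b,y)$, with $y$ leaving every bounded set. It is a \emph{Busemann point} if it is the limit along an almost-geodesic in the sense of Rieffel \cite{Rie}. For a horofunction $\xi$, the quantity
\[
d(x,y)+\xi(y)-\xi(x)\geq0
\]
measures the detour made in travelling from $x$ to $\xi$ by way of $y$. It tends to zero when $y$ runs along an almost-geodesic converging to $\xi$, and this is the starting point of the analysis in \cite[Section 3]{LW}. We shall ask that it vanishes exactly, for an open set of points $y$.

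\begin{Definition}\label{def:stable}
Let $\xi\colon M\to\mathbb{R}$. A set $O\subseteq M$ lies \emph{below} a set $B\subseteq M$ if
\[
d(x,y)=\xi(x)-\xi(y)\mbox{\quad for all $x\in B$ and $y\in O$}.
\]
We call $\xi$ \emph{stable} if there is a non-empty bounded open set below each bounded set.
\end{Definition}

Clearly, the composition of a stable function with a surjective isometry is stable. Given a stable $\xi$, we can choose inductively non-empty bounded open sets $O_k$ such that $O_k$ lies below
\[
B_k=B(b,k)\cup O_1\cup\dots\cup O_{k-1},
\]
where $B(b,k)$ is the open ball. Pick $y_k\in O_k$. Distances add up along the sequence $(y_k)_k$, and $d(\cdot,y_k)-d(b,y_k)=\xi-\xi(b)$ on $B_k$. So, if $M$ has no isolated points, $\xi-\xi(b)$ is a Busemann point.

We return to a Teichm\"uller space $M$, and denote by $\mathcal{F}(M)$ the set of functions $F\colon M\to(0,\infty)$ such that $F(b)=1$ and $\log F$ is stable.

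\begin{lemma}\label{lem:envelope}
For each $F\in\mathcal{F}(M)$ there is a set $W\subseteq\cQ$ such that
\[
F(x)=\max_{G\in W}G(x)\mbox{\quad for all }x\in M,
\]
and any two elements of $W$ agree on a non-empty open set.
\end{lemma}
\begin{proof}
Choose $O_k$, $B_k$ and $y_k$ as above for $\xi=\log F$. Let $W$ consist of the $G\in\cQ$ such that $G\leq F$ on $M$ and $G=F$ on $O_k$ for all sufficiently large $k$. We must find, for a given $x\in M$, an element of $W$ that equals $F$ at $x$.

Let $x\in B(b,j)$ and $k>j$. By (\ref{eq:max}) there is $G_k\in\cQ$ with $G_k(x)=F(x)$ and $G_k(x)/G_k(y_k)=e^{d(x,y_k)}$. As $O_k$ lies below $x$, we have $G_k(y_k)=F(y_k)$. The function $\log G_k$ is $1$-Lipschitz. Hence
\[
G_k(x')\leq e^{d(x',y_k)}F(y_k)=F(x')\mbox{\quad for all }x'\in B_k,
\]
and
\[
G_k(y)\geq e^{-d(x,y)}F(x)=F(y)\mbox{\quad for all $y\in O_m$ with $m\geq j$}.
\]
Thus $G_k=F$ on $O_m$ for $j\leq m<k$. The set $\{G\in\cQ\colon G(x)=F(x)\}$ is compact, and any cluster point of $(G_k)_k$ belongs to $W$.
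\end{proof}

\section{Busemann points of pinching rays}\label{sec:4}

In this section we show that $p_\gamma\in\mathcal{F}(M)$ for each $\gamma\in\cS$. We fix $\gamma$ and write $T=T_\gamma$. The letters $c$, $C$ and $t_0$ denote positive constants that depend only on $b$, $\gamma$ and the choice of pants below, and that may change from line to line. Constants written $C_y$ may also depend on $y\in M$.

In the structure $b$, choose geodesic pairs of pants on the two sides of $\gamma$. They may coincide, and their other cuffs are closed geodesics or cusps. For $t\geq1$, replace them by the pants in which $\gamma$ has length $e^{-t}$ and the other cuffs are unchanged. Glue as before, keeping the twist along $\gamma$ fixed as a fraction of its length. This gives a path $z_t\in\Tqc(b)$, which we call a \emph{pinching ray} of $\gamma$. We abbreviate $\ell_{z_t}$ to $\ell_t$.

Let $N_t$ be the part of the collar of $\gamma$ in $z_t$ bounded by the two equidistant curves of length one. In Fermi coordinates it is $[-w_t,w_t]\times\mathbb{R}/\mathbb{Z}$ with the metric
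\[
d\rho^2+e^{-2t}\cosh^2\!\rho\,d\theta^2,\mbox{\quad where }\cosh w_t=e^t.
\]
In particular, $t\leq w_t\leq t+1$.

Each pair of pants that we have changed is the double of a right-angled hexagon, possibly with ideal vertices in place of some sides. Remove from the hexagon its intersection with $N_t$. The truncated hexagon varies continuously with $e^{-t}$ in the compact interval $[0,e^{-1}]$, the truncating arcs becoming horocyclic at $0$, and none of its sides degenerates. So, there are uniformly bi-Lipschitz maps between the truncated hexagons that take sides to sides. They can be chosen isometric on the truncating arcs, on the remaining half-cuffs, and near the ideal vertices. Doubling and gluing, we obtain a constant $K\geq1$ and marking-preserving homeomorphisms $g_t\colon z_1\to z_t$ such that $g_t$ changes the lengths of paths outside $N_1$ by a factor of at most $K$, and maps $N_1$ onto $N_t$ preserving the coordinate $\theta$.

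An arc that crosses $N_t$ from $\rho=-w_t$ to $\rho=w_t$ has a \emph{winding} $k\in\mathbb{R}$, namely the total change of $\theta$. The geodesic arc with winding $k$ has length $D$ given by
\[
\cosh D=\cosh^2\!w_t\,\cosh(ke^{-t})+\sinh^2\!w_t.
\]
This formula, and a comparison with the path that runs along $\gamma$, give
\begin{equation}\label{eq:arc}
|k|e^{-t}+\max\{0,2t-3\}\leq D\leq|k|e^{-t}+2t+2.
\end{equation}

We call a curve $\eta\neq\gamma$ \emph{reduced} if $\ell_1(\eta)\leq\ell_1(T^n\eta)$ for all $n\in\mathbb{Z}$. By (\ref{eq:twist}), every curve other than $\gamma$ is of the form $T^n\eta$ with $\eta$ reduced.

\begin{lemma}\label{lem:pinch}
Let $\eta\in\cS$ and $i=i(\eta,\gamma)$. Then
\begin{equation}\label{eq:upper}
\ell_t(\eta)\leq C\ell_1(\eta)+2ti\leq Ct\,\ell_1(\eta)\mbox{\quad for all }t\geq1.
\end{equation}
If $\eta$ is reduced, then
\begin{equation}\label{eq:lower}
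\ell_t(T^n\eta)\geq|n|\,i\,e^{-t}+c\big(\ell_1(\eta)+ti\big)\mbox{\quad for all $t\geq t_0$ and $n\in\mathbb{Z}$}.
\end{equation}
\end{lemma}
\begin{proof}
For (\ref{eq:upper}) we may assume that $\eta\neq\gamma$. Apply $g_t$ to the geodesic $\eta$ in $z_1$, and straighten the $i$ arcs in $N_t$. By (\ref{eq:arc}), the result has length at most $K\ell_1(\eta)+(2t+2)i$. Since $i\leq C\ell_1(\eta)$ by (\ref{eq:collar}), we get (\ref{eq:upper}).

Now let $\eta$ be reduced, and let $\omega$ be the length of the part of the geodesic $T^n\eta$ in $z_t$ that lies outside $N_t$. The $i$ arcs inside $N_t$ are disjoint, so their windings differ by at most one. Hence there is an integer $n'$ such that, after applying $T^{-n'}$, all windings have absolute value at most two. By (\ref{eq:arc}),
\begin{equation}\label{eq:omega}
\ell_t(T^n\eta)\geq\omega+(2t-4)i+|n'|\,i\,e^{-t}.
\end{equation}
Carrying the untwisted curve back to $z_1$, we find that
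\[
\ell_1(\eta)\leq\ell_1(T^{n-n'}\eta)\leq K\omega+5i.
\]
The second inequality in (\ref{eq:twist}), applied at $z_1$, then gives
\[
|n-n'|\,i\,e^{-1}\leq\ell_1(T^{n-n'}\eta)+C\ell_1(\eta)\leq C(\omega+i).
\]
Substituting in (\ref{eq:omega}), we obtain
\[
\ell_t(T^n\eta)-|n|\,i\,e^{-t}\geq\omega+(2t-4)i-Ce^{-t}(\omega+i)\geq\tfrac12(\omega+ti)
\]
for $t\geq t_0$. As $\ell_1(\eta)+ti\leq C(\omega+ti)$, this proves (\ref{eq:lower}).
\end{proof}

The lower bound persists on balls of a definite radius. In infinite type, the points of such a ball need not be related to $z_t$ by any map of controlled distortion, so the proof uses only lengths of curves.

\begin{lemma}\label{lem:robust}
There are $r\in(0,1/2)$, $c'>0$ and $t_1$ such that, if $t\geq t_1$ and $y\in B(z_t,r)$, then
\[
\ell_y(T^n\eta)\geq|n|\,i(\eta,\gamma)\,\ell_y(\gamma)+c'\ell_1(\eta)
\]
for all reduced $\eta$ and all $n\in\mathbb{Z}$.
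\end{lemma}
\begin{proof}
Put $i=i(\eta,\gamma)$, $A=\ell_1(\eta)+ti$ and $\lambda=\ell_y(\gamma)$, and let $c$ be the constant in (\ref{eq:lower}). For $r<1/2$ and $t\geq\max\{1,t_0\}$ we have $\lambda\leq e^{r-t}\leq1$. Lemma~\ref{lem:twist}, applied at $y$, provides $m>0$ and $s_0$ with
\begin{equation}\label{eq:Vy}
\big|\ell_y(T^n\eta)-m-i|n\lambda-s_0|\big|\leq8i\mbox{\quad for all }n\in\mathbb{Z}.
\end{equation}
Taking $n=0$ and using (\ref{eq:upper}), we get $i|s_0|\leq\ell_y(\eta)+8i\leq C'A$, where $C'$ does not depend on $r$, $t$, $y$ or $\eta$.

Next choose an integer $N$ with $|N\lambda-s_0|\leq1$ and $|N|\lambda\geq|s_0|$. By (\ref{eq:Vy}) and (\ref{eq:lower}),
\[
m+9i\geq\ell_y(T^N\eta)\geq e^{-r}\big(cA+|N|\,i\,e^{-t}\big)\geq\tfrac12cA+e^{-2r}i|s_0|.
\]
Therefore $m-i|s_0|\geq(c/2-2rC')A-9i$. Using (\ref{eq:Vy}) once more, together with $i\leq A/t$, we find that
\[
\ell_y(T^n\eta)-|n|\,i\lambda\geq m-i|s_0|-8i\geq\Big(\frac c2-2rC'-\frac{17}{t}\Big)A
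\]
for every $n$. The last expression is at least $cA/4$ if $r$ is small and $t$ is large.
\end{proof}

\begin{theorem}\label{thm:stable}
For each $\gamma\in\cS$, the function $\log p_\gamma$ is stable.
\end{theorem}
\begin{proof}
Let $R>0$. We show that $B(z_t,r)$ lies below $B(z_1,R)$ when $t$ is large. Let $x\in B(z_1,R)$ and $y\in B(z_t,r)$, and put
\[
\kappa=\ell_x(\gamma)/\ell_y(\gamma)\geq e^{t-R-2}.
\]
For reduced $\eta$, the first inequality in (\ref{eq:twist}) and Lemma~\ref{lem:robust} give
\[
\ell_x(T^n\eta)\leq|n|\,i(\eta,\gamma)\,\ell_x(\gamma)+e^R\ell_1(\eta)\leq\kappa\,\ell_y(T^n\eta),
\]
provided that $c'\kappa\geq e^R$. So, $L(y,x)=\log\kappa$ for large $t$. On the other hand, (\ref{eq:upper}) shows that $L(x,y)\leq R+1+\log(Ct)$, which is smaller than $\log\kappa$ for large $t$. Thus $d(x,y)=\log\kappa=\log p_\gamma(x)-\log p_\gamma(y)$.
\end{proof}

We end the section by showing that an element of $\cP$ can be small on the pinching ray only if it is close to a multiple of $p_\gamma$.

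\begin{lemma}\label{lem:conc}
For all $p\in\cP$, $y\in M$ and $t\geq t_0$,
\begin{gather}
p(z_t)\leq Cp(b)+2t\,i(p,\gamma)\leq Ct\,p(b),\label{eq:growth}\\
|p(y)-p(b)p_\gamma(y)|\leq C_y\,p(z_t).\label{eq:conc}
\end{gather}
\end{lemma}
\begin{proof}
It suffices to consider length functions of curves. For these, (\ref{eq:growth}) follows from (\ref{eq:upper}) and (\ref{eq:collar}), and (\ref{eq:conc}) is trivial for $\gamma$ itself. Let $\eta$ be reduced. By (\ref{eq:twist}) and (\ref{eq:lower}),
\[
\big|\ell_y(T^n\eta)-|n|\,i(\eta,\gamma)\,\ell_y(\gamma)\big|\leq C_y\ell_1(\eta)\leq C_y\ell_t(T^n\eta).
\]
The same holds with $b$ in place of $y$. Multiplying the inequality for $b$ by $p_\gamma(y)$ and combining the two gives (\ref{eq:conc}) for $T^n\eta$.
\end{proof}

\section{Three types of stable Busemann points}\label{sec:5}

We say that $p\in\cP$ is \emph{invisible} if $i(p,\delta)=0$ for all $\delta\in\cS$. In infinite type, such functions arise as limits along curves that leave every compact subset of $S$.

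\begin{proposition}\label{prop:types}
Let $F\in\mathcal{F}(M)$, and let $W$ be as in Lemma~\ref{lem:envelope}. Then one of the following holds.
\begin{enumerate}
\item[$(0)$] Each $G\in W$ is of the form $p$ or $1/p$, with $p\in\cP$ invisible.
\item[$(+)$] Each $G\in W$ lies in $\cP$, and the function $i(G,\cdot)$ on $\cS$ is non-zero and independent of $G$.
\item[$(-)$] Each $G\in W$ satisfies $1/G\in\cP$, and the function $i(1/G,\cdot)$ on $\cS$ is non-zero and independent of $G$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $G,G'\in W$. By Lemma~\ref{lem:analytic}, there is $y\in M$ such that $G$ and $G'$ agree on all twist lines through $y$. Write $G=p^{\pm1}$ with $p\in\cP$, and apply Lemma~\ref{lem:int}(i). If $p$ is invisible, then $G$ is constant on all these lines. If not, then $G$ tends to infinity along one of them when $G=p$, and to zero along one of them when $G=1/p$. Moreover, $G$ tends to zero along none of them in the first case, and to infinity along none of them in the second. So, the restriction of $G$ to the lines determines which case occurs. In the last two cases it also determines $i(p,\delta)=\lim_{s\to\infty}p(y^s)/s$ for each $\delta$. Hence $G$ and $G'$ fall under the same case, with the same intersection numbers.
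\end{proof}

We fix a set $W$ for each $F\in\mathcal{F}(M)$, and say that $F$ has \emph{type} $(0)$, $(+)$ or $(-)$ accordingly. Note that $G(b)\leq1$ for all $G\in W$, with equality for at least one $G$. The types can be told apart on twist lines and on pinching rays.

\begin{lemma}\label{lem:ontwist}
Let $F\in\mathcal{F}(M)$. If $F$ has type $(0)$, then it is constant on every twist line. If $F$ has type $(-)$, then for each $\delta\in\cS$ the sequence $F(b_n)$, with $b_n$ as in Lemma~\ref{lem:int}(ii), is either constant or tends to zero, and it tends to zero for some $\delta$.
\end{lemma}
\begin{proof}
The first statement follows from Lemma~\ref{lem:int}(i). For the second, let $j(\delta)$ be the common value of $i(1/G,\delta)$ for $G\in W$. If $j(\delta)=0$, then each $G\in W$, and hence $F$, is constant on the twist line. If $j(\delta)>0$, then Lemma~\ref{lem:int}(ii) shows that $1/G(b_n)\to\infty$ uniformly over $G\in W$.
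\end{proof}

\begin{lemma}\label{lem:onpinch}
Let $z_t$ be a pinching ray of $\gamma$, let $t\geq t_0$, and let $F\in\mathcal{F}(M)$. If $F$ has type $(0)$, then
\[
1/C\leq F(z_t)\leq C.
\]
If $F$ has type $(+)$, then
\[
F(z_t)\leq Ct\mbox{\quad and\quad}|F(y)-p_\gamma(y)|\leq C_yF(z_t)\mbox{\quad for all }y\in M.
\]
The constants do not depend on $F$ or $t$.
\end{lemma}
\begin{proof}
On the twist line through $b$ of a curve that crosses $\gamma$, choose a point $y$ with $p_\gamma(y)\geq2$. If $p\in\cP$ is invisible, then $p(y)=p(b)$, so (\ref{eq:conc}) gives $p(b)\leq Cp(z_t)$. By (\ref{eq:growth}) we also have $p(z_t)\leq Cp(b)$. Thus, in type $(0)$, we have $G(b)/C\leq G(z_t)\leq CG(b)$ for every $G\in W$.

In type $(+)$, Lemma~\ref{lem:conc} gives
\[
G(z_t)\leq Ct\,G(b)\mbox{\quad and\quad}|G(y)-G(b)p_\gamma(y)|\leq C_yF(z_t)
\]
for every $G\in W$. In both cases, the conclusion follows on taking the maximum over $G\in W$.
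\end{proof}

\section{Isometric actions on stable Busemann points}\label{sec:6}

Let $f\colon M\to M'$ be a surjective isometry as in Theorem~\ref{thm:1.1}, and let $\cS'$ be the set of curves on $S'$. We take $b'=f(b)$ as the base-point of $M'$. By Theorem~\ref{thm:stable},
\[
F_\beta=p_\beta\circ f\in\mathcal{F}(M)\mbox{\quad and\quad}F'_\alpha=p_\alpha\circ f^{-1}\in\mathcal{F}(M')
\]
for all $\beta\in\cS'$ and $\alpha\in\cS$. We shall prove that each $F_\beta$ is again the normalised length function of a curve. The first step rules out an exchange of $L$ with its reverse.

\begin{lemma}\label{lem:nominus}
None of the functions $F_\beta$ and $F'_\alpha$ has type $(-)$.
\end{lemma}
\begin{proof}
By symmetry it suffices to treat $F_\beta$. Suppose that it has type $(-)$. By Lemma~\ref{lem:ontwist}, there is $\delta\in\cS$ such that $F_\beta(b_n)\to0$; in other words, the length of $\beta$ in $f(b_n)$ tends to zero. Choose $\beta'\in\cS'$ crossing $\beta$, and put $\beta_k=T_\beta^k\beta'$. Each $\beta_k$ crosses $\beta$, so (\ref{eq:collar}) implies that $F_{\beta_k}(b_n)\to\infty$ as $n\to\infty$. By Lemma~\ref{lem:ontwist}, $F_{\beta_k}$ must have type $(+)$. In particular, there is $q_k\in P$ with $q_k\leq F_{\beta_k}$.

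It follows from (\ref{eq:twist}) that $p_{\beta_k}\to p_\beta$ pointwise on $M'$. So, any cluster point $q\in P$ of $(q_k)_k$ satisfies $q\leq F_\beta$, and hence $q(b_n)\to0$. This contradicts Lemma~\ref{lem:int}(i).
\end{proof}

\begin{proposition}\label{prop:curve}
If $F_\beta$ has type $(+)$, then $F_\beta=p_\alpha$ for some $\alpha\in\cS$.
\end{proposition}
\begin{proof}
Choose $G\in\cP$ and $\delta\in\cS$ with $G\leq F_\beta$ and $i(G,\delta)>0$. Let $z_t$ be a pinching ray of $\beta$ in $M'$, and put $x_t=f^{-1}(z_t)$. In this proof $t$ is large, and constants are independent of $t$.

We have $G(x_t)\leq p_\beta(z_t)<Ce^{-t}\,i(G,\delta)$. Multiples of length functions are dense in $\cP$, and $i(\cdot,\delta)$ is continuous. So, for each $t$ there is $\eta_t\in\cS$ with
\[
\ell_{x_t}(\eta_t)<Ce^{-t}\,i(\eta_t,\delta).
\]
On the other hand, $F'_\delta$ has type $(0)$ or $(+)$ by Lemma~\ref{lem:nominus}, so Lemma~\ref{lem:onpinch} gives
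\[
\ell_{x_t}(\delta)=\ell_b(\delta)F'_\delta(z_t)\leq Ct.
\]
By Lemma~\ref{lem:short}, there is a curve $\alpha_t$ crossing $\delta$ with $\ell_{x_t}(\alpha_t)\leq C\sqrt t\,e^{-t/2}$. Its collar in $x_t$ has radius at least $t/3$. Comparing this with the length of $\delta$ in (\ref{eq:collar}), we find that
\begin{equation}\label{eq:boundedint}
1\leq i(\alpha_t,\delta)\leq C.
\end{equation}

Since $\alpha_t$ crosses $\delta$, the lengths $\ell_b(\alpha_t)$ are bounded away from zero. Hence
\[
F'_{\alpha_t}(z_t)=\ell_{x_t}(\alpha_t)/\ell_b(\alpha_t)\to0\mbox{\quad as }t\to\infty.
\]
By Lemmas~\ref{lem:onpinch} and~\ref{lem:nominus}, $F'_{\alpha_t}$ has type $(+)$ for large $t$. The last inequality in Lemma~\ref{lem:onpinch} now shows that $F'_{\alpha_t}\to p_\beta$ pointwise on $M'$. Equivalently, $p_{\alpha_t}\to F_\beta$ pointwise on $M$.

In particular, $F_\beta\in P$. As $F_\beta\geq G$, Lemma~\ref{lem:int} gives
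\[
\lim_{t\to\infty}\frac{i(\alpha_t,\delta)}{\ell_b(\alpha_t)}=i(F_\beta,\delta)\geq i(G,\delta)>0.
\]
Together with (\ref{eq:boundedint}), this implies that $\ell_b(\alpha_t)$ is bounded. Only finitely many closed geodesics of bounded length in $b$ meet the compact set $\delta$. So, $\alpha_t$ is equal to a fixed curve $\alpha$ along a sequence $t\to\infty$, and $F_\beta=p_\alpha$.
\end{proof}

\begin{theorem}\label{thm:curves}
There are a bijection $\phi\colon\cS\to\cS'$ and a constant $c>0$ such that
\[
\ell_{f(x)}(\phi\alpha)=c\,\ell_x(\alpha)\mbox{\quad and\quad}i(\phi\alpha,\phi\delta)=c\,i(\alpha,\delta)
\]
for all $x\in M$ and $\alpha,\delta\in\cS$.
\end{theorem}
\begin{proof}
Choose a point $b^s\neq b$ on a twist line through $b$. Since $d(b',f(b^s))>0$, there is $\beta\in\cS'$ with $F_\beta(b^s)\neq1$. By Lemmas~\ref{lem:ontwist} and~\ref{lem:nominus}, this $F_\beta$ has type $(+)$.

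Now suppose that $F_\beta$ has type $(+)$ and that $\beta'$ crosses $\beta$. By Proposition~\ref{prop:curve}, $F_\beta=p_\alpha$ for some $\alpha\in\cS$. Let $z_t$ be a pinching ray of $\alpha$ in $M$. The length of $\beta$ in $f(z_t)$ tends to zero, so $F_{\beta'}(z_t)\to\infty$ by (\ref{eq:collar}). Lemmas~\ref{lem:onpinch} and~\ref{lem:nominus} imply that $F_{\beta'}$ has type $(+)$. As any two curves are crossed by a third, all the $F_\beta$ have type $(+)$.

Thus each $F_\beta$ is of the form $p_\alpha$, and by symmetry each $F'_\alpha$ is of the form $p_\beta$. The function $p_\alpha$ determines $\alpha$, since by (\ref{eq:lower}) no other curve becomes arbitrarily short along a pinching ray of $\alpha$. We obtain a bijection $\phi\colon\cS\to\cS'$ and constants $c_\alpha>0$ with
\[
\ell_{f(x)}(\phi\alpha)=c_\alpha\ell_x(\alpha)\mbox{\quad for all $x\in M$ and $\alpha\in\cS$}.
\]

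Let $\alpha,\delta\in\cS$, and again let $z_t$ be a pinching ray of $\alpha$. The curve $\phi\alpha$ has length $c_\alpha e^{-t}$ in $f(z_t)$. By (\ref{eq:collar}) and (\ref{eq:upper}),
\[
2(t-\log c_\alpha)\,i(\phi\alpha,\phi\delta)\leq\ell_{f(z_t)}(\phi\delta)\leq c_\delta\big(C\ell_{z_1}(\delta)+2t\,i(\alpha,\delta)\big)
\]
for large $t$. Hence $i(\phi\alpha,\phi\delta)\leq c_\delta\,i(\alpha,\delta)$. The same argument for $f^{-1}$ gives the opposite inequality. Since intersection numbers are symmetric, it follows that $c_\alpha=c_\delta$ whenever $\alpha$ crosses $\delta$. Therefore $c_\alpha$ does not depend on $\alpha$.
\end{proof}

\section{The isometry groups}\label{sec:7}

It remains to realise $\phi$ by a homeomorphism. The \emph{complexity} of a surface is the supremum of the number of distinct pairwise disjoint curves on it. It is $3g-3+n$ for the surface $S_{g,n}$ of genus $g$ with $n$ punctures, and it is infinite exactly when the surface has infinite type. We use the following results about a bijection $\phi\colon\cS\to\cS'$ such that $\phi$ and $\phi^{-1}$ preserve disjointness.

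\begin{enumerate}[(R1)]
\item If $S$ and $S'$ have infinite type, then $\phi$ is induced by a homeomorphism. This is due to Hern\'andez Hern\'andez, Morales and Valdez \cite{HMV} and to Bavard, Dowdall and Rafi \cite{BDR}.
\item If $S$ and $S'$ have finite complexity at least two, then they are homeomorphic, unless they form one of the pairs $\{S_{1,2},S_{0,5}\}$ and $\{S_{2,0},S_{0,6}\}$. If they are homeomorphic, then $\phi$ is induced by a homeomorphism, provided that in the case of $S_{1,2}$ it preserves the set of separating curves. This is due to Ivanov \cite{Iva}, Korkmaz \cite{Kor} and Luo \cite{Luo}; see \cite{Luo} for this form.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:1.1}]
Let $\phi$ and $c$ be as in Theorem~\ref{thm:curves}. Both $\phi$ and $\phi^{-1}$ preserve disjointness, so $S$ and $S'$ have the same complexity. It suffices to find a homeomorphism $h$ that induces $\phi$. Indeed, $h$ preserves intersection numbers, so $c=1$. Then $f(x)$ and $h_*x$ assign the same length to every curve, and they coincide by (F3).

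If the complexity is infinite, then $h$ is provided by (R1).

Suppose that the complexity is finite and at least two. In a pants decomposition of $S$, some curve $\alpha$ separates two distinct pairs of pants. Consider the curves that are disjoint from, and different from, all the pants curves other than $\alpha$. They are the curves of a four-holed sphere, so their least positive intersection number is two. Since $\phi$ takes pants decompositions to pants decompositions, their images are the curves of a four-holed sphere or a one-holed torus in $S'$. Among the images, the least positive intersection number is therefore at most two, and so $c\leq1$. By symmetry, $c=1$.

A curve is non-separating if and only if some curve meets it exactly once. Hence $\phi$ preserves the set of separating curves, and $S$ has genus zero if and only if $S'$ does. This excludes the two exceptional pairs in (R2), which now provides $h$.

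Finally, suppose that the complexity is one, so that each surface is $S_{1,1}$ or $S_{0,4}$. If they are homeomorphic, then $c=1$, because $\phi$ is a bijection. The curves are indexed by their slopes, and those with the least positive intersection number are the neighbours in the Farey graph. So, $\phi$ is an automorphism of this graph, and thus an element of $\mathrm{PGL}(2,\mathbb{Z})$. Every such element is induced by a homeomorphism. If $S=S_{1,1}$ and $S'=S_{0,4}$, we apply this to $\iota^{-1}\circ f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1.2}]
Each $h\in\mathrm{Mod}^\pm(M)$ induces a bijection of $M$ that preserves $L$, and each bijection that preserves $L$ preserves $d$. By Theorem~\ref{thm:1.1}, every element of $\mathrm{Isom}(M,d)$ is of the form $h_*$ with $h_*M=M$.
\end{proof}

The Hilbert geometry of a simplex of dimension at least two has an isometry, the coordinate-wise reciprocal, that exchanges the Funk and reverse-Funk metrics \cite{LW}. Theorem~\ref{thm:1.1} shows that Teichm\"uller spaces have no such map. A bijection $f\colon M\to M'$ with $L(f(x),f(y))=L(y,x)$ would be an isometry of $d$. It would therefore preserve $L$, and $L$ would be symmetric. But along a pinching ray we have $L(z_t,z_1)\geq t-1$, whereas $L(z_1,z_t)\leq\log(Ct)$ by (\ref{eq:upper}).

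The direct analogue of Hilbert's projective metric in this setting is the sum $L(x,y)+L(y,x)$. Our argument does not cover it, because the proof of Theorem~\ref{thm:stable} relies on discarding the smaller of the two terms. We conjecture that Theorem~\ref{thm:1.1} holds for this metric as well.

\end{document}
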